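\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title{Hyper-K\"ahler model geometries near\\ arbitrarily singular Lagrangian fibers}
\author{Claude}
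\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a compact isotropic subvariety of a holomorphic symplectic manifold, for example a fiber of a complex integrable system. We show that, whatever the singularities of $F$, a neighborhood of $F$ is hyper-K\"ahler in a given K\"ahler class if and only if the holomorphic symplectic form can be deformed near $F$ in the direction of that class. This extends existence theorems of Feix, Kaledin and Mayrand from smooth to singular Lagrangians.

The deformation exists for scale-invariant integrable systems, and on the symplectic leaves of compact K\"ahler Poisson manifolds without holomorphic $2$-forms. These systems therefore have hyper-K\"ahler model geometries at all of their singular fibers, including those with mutually non-local vanishing cycles, where there is no model of Ooguri-Vafa type.
\end{abstract}

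\section{Introduction}

This paper constructs hyper-K\"ahler metrics near singular fibers of complex integrable systems, with no restriction on the singularities of the fiber. In the formalism of Gaiotto, Moore, and Neitzke \cite{GMN}, a global metric is obtained by correcting the semi-flat metric away from the singular fibers and a model geometry near them. Fredrickson and Zimet \cite{FZ} construct such models when the light charges are mutually local, that is, when the vanishing cycles have zero intersection numbers. Their models generalize the Ooguri-Vafa metric \cite{OV,GW} and are given by explicit formulas.

In rank at least two, mutual locality commonly fails in codimension two, for instance at Argyres--Douglas points \cite{AD}. No formula is available there. Hyper-K\"ahler metrics near such fibers have come from global constructions, such as Yau's theorem or Hitchin's equations. We give a necessary and sufficient condition, local along the fiber, for a model to exist.

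\bigskip
\noindent\textbf{Models.} Let $(X,\sigma)$ be a holomorphic symplectic manifold of complex dimension $2r$. We call a K\"ahler form $\omega$ \emph{hyper-K\"ahler} if $(\Real\sigma,\Imag\sigma,\omega)$ are the K\"ahler forms of a hyper-K\"ahler metric. In that case $\sigma+2i\zeta\omega+\zeta^2\bar\sigma$ is a holomorphic symplectic form, for its own complex structure, for every $\zeta\in\CC$. (This is $2i\zeta\,\varpi(\zeta)$ in the notation of \cite{FZ}.) By a \emph{twistor deformation} in the direction of a K\"ahler form $\omega_0$ we mean a family
\begin{equation}\label{eq:def}
\sigma_\zeta=\sigma+2i\zeta\,\omega_0+\zeta^2\,d\beta_\zeta\qquad\text{with}\qquad\sigma_\zeta^{\,r+1}=0,
\end{equation}
where $\beta_\zeta$ is a smooth family of $1$-forms, defined and holomorphic in $\zeta$ for $\zeta$ near $0$. It is a deformation of $(X,\sigma)$ as a holomorphic symplectic manifold, over an arbitrarily small disc, and is subject to no reality condition.

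\begin{thm}\label{thm:main}
Let $F\subset X$ be a compact isotropic analytic subset and let $\kappa\in H^2(F,\RR)$. The following are equivalent.
\begin{enumerate}[(i)]
\item A neighborhood of $F$ carries a hyper-K\"ahler form in the class $\kappa$.
\item A neighborhood of $F$ carries a K\"ahler form $\omega_0$ in the class $\kappa$ and a twistor deformation in the direction of $\omega_0$.
\end{enumerate}
Given $\omega_0$ as in (ii), the hyper-K\"ahler form can be taken to be $\omega_0+dd^c\varphi$.
\end{thm}

Every fiber of a proper K\"ahler Lagrangian fibration is isotropic \cite{Mat}, so the theorem applies to all such fibers, reducible or non-reduced ones included. Hitchin's unobstructedness argument \cite{Hit} supplies (ii) in two large classes.

\begin{thm}\label{thm:poisson}
Let $M$ be a compact K\"ahler orbifold with a holomorphic Poisson structure. Suppose that either
\begin{enumerate}[(a)]
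\item $M$ has no non-zero holomorphic $2$-form, or
\item a circle acts holomorphically on $M$ and multiplies the Poisson structure by a non-trivial character.
\end{enumerate}
Let $X$ be a symplectic leaf of the manifold locus of $M$. Then every compact isotropic analytic subset of $X$ has a hyper-K\"ahler neighborhood in $X$, in the restriction of any K\"ahler class of $M$.
\end{thm}

Case (a) includes the compactified Jacobian of any integral plane curve, inside its integrable system on $\PP^2$. Case (b) includes every fiber of a scale-invariant integrable system with smooth quasi-projective total space. See Examples \ref{ex:plane} and \ref{ex:cone}.

The closest earlier work concerns smooth $F$. Feix \cite{Feix} and Kaledin \cite{Kal} treat the zero section of a cotangent bundle. Mayrand \cite{May} showed that, near a smooth Lagrangian, a suitable deformation of $\sigma$ gives a hyper-K\"ahler metric, and the form of our criterion is taken from his paper. The constructions of Feix and Mayrand use the complexification of $F$ as the general fiber of the twistor space, which is impossible when $F$ is singular. Hyper-K\"ahler cone structures on symplectic singularities, which are related to case (b), are studied by Odaka \cite{Oda}.

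We do not prove that (ii) holds for every analytic germ of a Lagrangian fibration. Also, unlike the models of \cite{FZ}, ours are not explicit: we neither estimate the size of the neighborhood nor compare the metric with the semi-flat one.

\bigskip
\noindent\textbf{Method.} We extend the metric over $F$ one small piece at a time. At each step we have a metric near a compact set $S\subset F$, and we add a set $B$ lying in a smooth Lagrangian. The new twistor space is glued from two parts. The inner part comes from \eqref{eq:def}, and over $B$ the middle part is the complexification used by Feix. The gluing map is at first only smooth, and must be corrected to a holomorphic one.

Two requirements conflict. Over $B$, the parts overlap only on a very small circle $|\zeta|=\eps$. But the correction needs Stein neighborhoods of the gluing locus, and near the singularities of $F$ we can produce these only for $|\zeta|=1$, where $F$ is isotropic for the K\"ahler form. We therefore glue along a contour $|\zeta|=\lambda(x)$ that depends on the point $x\in F$, with $\lambda=1$ near $S$ and $\lambda=\eps$ away from $S$. The correction then follows the scheme of H\"ormander--Wermer \cite{HW}, in the symplectic form of Forstneri\v{c}--L{\o}w--{\O}vrelid \cite{FLO}.

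\subsubsection*{Outline/Key Results}
\begin{itemize}
\item In \S\ref{sec:setup}, we fix the data and encode pieces of twistor space by $1$-forms.
\item In \S\ref{sec:ass}, we state our one assumption and check it in the Poisson setting. This reduces Theorem \ref{thm:poisson} to Theorem \ref{thm:main}.
\item In \S\ref{sec:stein}, we construct Stein neighborhoods of singular isotropic sets, using functions built in Appendix \ref{sec:app}.
\item In \S\ref{sec:model}, we carry out the extension step (Proposition \ref{prop:ext}) and prove Theorem \ref{thm:main}.
\end{itemize}

\section{Set up}\label{sec:setup}

\subsection{Basic data}
We are given:
\begin{enumerate}[(D1)]
\item a holomorphic symplectic manifold $(X,\sigma)$ of complex dimension $2r$;
\item a compact analytic subset $F\subset X$ which is \emph{isotropic}, meaning that $\sigma$ vanishes on its regular locus;
\item a K\"ahler form $\omega_0$ near $F$.
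\end{enumerate}
We shrink $X$ around $F$ whenever convenient. We write $d^c=i(\dbar-\partial)$. The letters $c,C$ denote positive constants that may change from line to line.

\begin{lem}\label{lem:iso}
The form $\sigma$ pulls back to zero under every smooth map with image in $F$, and is exact near $F$.
\end{lem}
\begin{proof}
Take a complex Whitney stratification of $F$. By Whitney's condition (a), $\sigma$ vanishes on every stratum. On a dense open subset of its domain, a map into $F$ locally takes values in one stratum, which gives the first claim. Hence the periods of $\sigma$ on a subanalytic triangulation of $F$ vanish, and $F$ is a deformation retract of a neighborhood.
\end{proof}

Since $\bar\sigma$ is exact near $F$, the family $\sigma+2i\zeta\omega+\zeta^2\bar\sigma$ of a hyper-K\"ahler form has the shape \eqref{eq:def}. This proves (i)$\Rightarrow$(ii) in Theorem \ref{thm:main}.

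\subsection{Twistor forms}\label{sec:forms}
For complex forms on $X\times\CC_\zeta$, we write $\equiv$ for equality modulo $d\zeta$; terms containing $d\bar\zeta$ are kept. We normalize $1$-forms to have no $d\zeta$ component, and write $A\sim A'$ if $A-A'\equiv df$ for some function $f$. Put
\[
\varpi_0=\sigma+2i\zeta\omega_0+\zeta^2\bar\sigma,\qquad \Theta_A=\varpi_0+dA .
\]
Then $d\Theta_A\equiv0$.

\begin{defn}
A $1$-form $A$ on an open subset of $X\times\CC$ is a \emph{twistor form} if $\Theta_A^{r+1}\equiv0$ and $\Theta_A^r\wedge\bar\Theta_A^r\wedge d\zeta\wedge d\bar\zeta$ vanishes nowhere. It is \emph{real} if $\tau^*\bar A\equiv\zeta^{-2}A$, where $\tau(x,\zeta)=(x,-1/\bar\zeta)$.
\end{defn}

For a twistor form, $\Theta_A^r\wedge d\zeta$ is closed and decomposable. It therefore defines an integrable complex structure $J_A$, for which $\zeta$ is holomorphic and $\Theta_A$ is a relative holomorphic symplectic form. If $A$ is real, then $\tau$ is antiholomorphic. If $\omega_0+dd^c\varphi$ is hyper-K\"ahler, then
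\[
A_\varphi=2i\zeta\,d^c\varphi
\]
is a real twistor form, and $J_{A_\varphi}$ is the usual complex structure of the twistor space.

All maps between subsets of $X\times\CC$ will commute with $\zeta$. Let $g$ be such a map, defined on an open subset of $Y\times\CC$ for a submanifold $Y\subset X$ and $C^0$-close to the inclusion. Join the inclusion to $g$ by the homotopy $g_t$ along geodesics of a fixed metric on $X$, and set
\[
g^\star A=g^*A+\int_0^1 g_t^*(\iota_{\dot g_t}\varpi_0)\,dt .
\]
Homotopies commuting with $\zeta$ preserve the ideal generated by $d\zeta$. So Cartan's formula and Stokes' theorem give
\begin{equation}\label{eq:star}
\Theta_{g^\star A}\equiv g^*\Theta_A,\qquad (g\circ h)^\star A\sim h^\star g^\star A,\qquad \tfrac{d}{dt}\,h_t^\star A\sim h_t^*(\iota_{v_t}\Theta_A),
\end{equation}
where $h_t$ is the flow of a small vector field $v_t$ tangent to the fibers of $\zeta$.

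We use the twistor theorem in the following form.

\begin{thm}[{\cite[\S3(F)]{HKLR}}]\label{thm:HKLR}
Let $\mathcal Z\to\PP^1$ be a holomorphic submersion with an $\OO(2)$-valued relative holomorphic symplectic form and a compatible real structure covering the antipodal map. The real sections with normal bundle $\OO(1)^{2r}$ form a pseudo-hyper-K\"ahler manifold. Evaluation at $\zeta$ is a local diffeomorphism. It pulls the symplectic form of the fiber back to $\sigma+2i\zeta\omega+\zeta^2\bar\sigma$, where $\Real\sigma,\Imag\sigma,\omega$ are the three pseudo-K\"ahler forms.
\end{thm}

\section{Assumption near $F$}\label{sec:ass}

Our only assumption is the following.
\begin{enumerate}
\item[(A)] Near $F$ there is a twistor deformation in the direction of $\omega_0$.
\end{enumerate}
Rescaling $\zeta$ shows that (A) is unchanged when $\omega_0$ is multiplied by a positive constant. In particular, the volume of the fiber plays no role.

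By Lemma \ref{lem:iso}, (A) gives a twistor form $A_*=O(\zeta^2)$ near $F\times\{0\}$ with $\Theta_{A_*}\equiv\sigma_\zeta$. Our metrics will come with an identification of their twistor spaces with this family near $\zeta=0$.

\begin{defn}\label{def:marked}
A \emph{marked solution} near a compact set $K\subset F$ consists of
\begin{itemize}
\item a real function $\varphi$ near $K$ such that $\omega_0+dd^c\varphi$ is hyper-K\"ahler, and
\item a map $m$, equal to the identity on $\zeta=0$, and a function $f=O(|\zeta|^2)$, both defined near $K\times\{0\}$, such that
\begin{equation}\label{eq:marked}
m^\star A_*\equiv4\zeta\,\partial\varphi+df .
\end{equation}
\end{itemize}
\end{defn}

Note that $4\zeta\partial\varphi\equiv A_\varphi+d(2\zeta\varphi)$. So $m$ is holomorphic from $J_{A_\varphi}$ to $J_{A_*}$. Differentiating \eqref{eq:marked} at $\zeta=0$ gives
\begin{equation}\label{eq:firstorder}
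\iota_{\partial_\zeta m}\sigma=4\,\partial\varphi .
\end{equation}

\subsection*{Extended example: symplectic leaves}
The next proof is the argument of Hitchin \cite{Hit}, which followed work of Goto \cite{Goto}. We repeat it because we need the higher-order terms to be exact.

\begin{prop}\label{prop:poisson}
In the situation of Theorem \ref{thm:poisson}, every K\"ahler class of $M$ contains a K\"ahler form $\omega_0$ whose restriction to $X$ satisfies (A).
\end{prop}
\begin{proof}
For a $(1,1)$-form $\gamma$ on $X$, completing the square gives a unique $(0,2)$-form $Q(\gamma)$ such that $\sigma+\gamma+Q(\gamma)$ has rank $2r$. It is a fixed multiple of the contraction of the Poisson bivector with $\gamma\wedge\gamma$. The same formula defines $Q$ on $M$, compatibly with restriction to $X$. It thus suffices to find $(0,1)$-forms $b=O(\zeta^2)$ on $M$ with
\begin{equation}\label{eq:MC}
\dbar b=Q(2i\zeta\omega_0+\partial b),
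\end{equation}
since we can then take $\sigma_\zeta=\sigma+2i\zeta\omega_0+db$. In case (b), choose $\omega_0$ invariant under the circle.

Let $G$ be the Green operator. By the implicit function theorem and elliptic regularity, the equation $b=\dbar^*G\,Q(2i\zeta\omega_0+\partial b)$ has a smooth solution $b=O(\zeta^2)$, holomorphic in small $\zeta$. Suppose that \eqref{eq:MC} holds modulo $\zeta^k$, with $k\ge2$, and let $Q_k$ be the coefficient of $\zeta^k$ on its right side.

Locally $2i\zeta\omega_0+\partial b=\partial a$, for a $(0,1)$-form $a=O(\zeta)$ with $\dbar a=\dbar b$. Then $Q(\partial a)$ is a fixed multiple of the Poisson bracket $\{a,a\}$. Modulo $\zeta^{k+1}$, the form $\dbar\{a,a\}$ is a multiple of $\{\{a,a\},a\}$, which vanishes by the Jacobi identity. So $\dbar Q_k=0$.

The harmonic part of $Q_k$ also vanishes. In case (a) this is because $H^{0,2}(M)=0$. In case (b), harmonic forms are invariant, while $Q_k$ transforms by the $(k-1)$st power of the character. Hence $Q_k=\dbar\dbar^*GQ_k$, and \eqref{eq:MC} holds modulo $\zeta^{k+1}$.
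\end{proof}

\begin{ex}[Plane curves]\label{ex:plane}
Let $C\subset\PP^2$ be an integral curve of degree at least $3$, and let $E$ be a smooth cubic meeting it transversally. Let $M$ be the moduli space of stable one-dimensional sheaves on $\PP^2$ of the same degree and Euler characteristic $1$. It is smooth and projective, and its cohomology is algebraic \cite{Mar}, so (a) holds. The cubic defines a Poisson structure on $M$. The leaf $X$ of sheaves whose support meets $E$ in $C\cap E$ is an integrable system \cite{DM,BG}. Its fiber over $C$ is the compactified Jacobian of $C$, which therefore has a hyper-K\"ahler neighborhood. The singularities of $C$ are arbitrary. For example, $y^a=x^b$ gives the Argyres--Douglas point of type $(A_{a-1},A_{b-1})$.
\end{ex}

\begin{ex}[Scale-invariant systems]\label{ex:cone}
Let $X$ be smooth and quasi-projective, with a $\CC^\times$-action under which $\sigma$ has weight $w>0$. Suppose that the fixed locus is compact and that $\lim_{t\to0}t\cdot x$ exists for all $x$. This holds whenever $X$ has a proper equivariant map to a vector space with positive weights. The quotient of $X\times\CC_s$ by $\CC^\times$, with the unstable locus removed, is a projective orbifold containing $X=\{s=1\}$ \cite{HRV}. The bivector $s^w\sigma^{-1}$ descends to it, and (b) holds.
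\end{ex}

\section{Stein neighborhoods}\label{sec:stein}

In this section, $(W,J)$ is a complex manifold with a real-analytic Hermitian metric, and $K\subset W$ is a compact subanalytic set. We assume that $K$ is \emph{isotropic for the metric}: $JT\perp T$ for every tangent space $T$ to a submanifold contained in $K$. For related convexity results on smooth and mildly singular Lagrangians, see \cite{DS,DG,SS}.

\begin{prop}\label{prop:stein}
There is a neighborhood $\Omega$ of $K$ with the following property. For every neighborhood $V$ of $K$, there is a smooth strictly plurisubharmonic function near $\bar\Omega$ which is negative on $K$ and positive on $\bar\Omega\setminus V$.
\end{prop}

\subsection{Barriers}
Most of the proof is local. By the Janet--Cartan theorem, we embed a neighborhood of a point of $K$ analytically and isometrically in some $\RR^N$. We apply Proposition \ref{prop:adapted} to the part of $K$ in a closed ball about this point. It provides a stratification and a function $f$. A $C^1$ function is \emph{adapted} if it is smooth off $K$ and its gradient along $K$ is tangent to the strata.

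The Levi form of the restriction of a function $u$ to $W$ is
\[
\Lv u(v)=\Hess u(v,v)+\Hess u(Jv,Jv)+O(|\nabla u||v|^2).
\]
For a $1$-form $\theta$, we write $\|\theta\|^2(v)=\theta(v)^2+\theta(Jv)^2$.

Fix a point $p$ of a stratum $Z$. For $z$ near $p$, let $\pi z$ be the nearest point of $Z$, let $d=|z-\pi z|$ and $\nu=(z-\pi z)/d$, and let $P^\perp$ be the projection normal to $T_{\pi z}Z$. Proposition \ref{prop:adapted} says that $f$ is adapted, that $f|_Z$ is $C^{1,1}$ near $p$, and that
\begin{equation}\label{eq:f}
\nabla f(z)=\nabla f(\pi z)+d\log(1/d)\,\nu+O(d),\qquad \Hess f\ge\log(1/d)P^\perp-C\quad\text{off }K.
\end{equation}
Integrating along normal segments gives
\begin{equation}\label{eq:flower}
f(z)\ge f(p)+\nabla f(p)\cdot(z-p)-C|z-p|^2+\tfrac12d^2\log(1/d).
\end{equation}
Since $Z$ is isotropic, \eqref{eq:f} also shows that
\begin{equation}\label{eq:blowup}
\text{the least eigenvalue of $\Lv f$ tends to $+\infty$ as one approaches $K$.}
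\end{equation}

We call an adapted function $u$ \emph{supported} if $u(z)\ge u(x)+\nabla u(x)\cdot(z-x)-C_x|z-x|^2$ near each point $x\in K$ of its domain. Adapted $C^{1,1}$ functions are supported, and so is $f$.

Put $\Pi=P^\perp-\nu\otimes\nu$ and $Q(v)=|\Pi v|^2+|\Pi Jv|^2$. In the limit $z\to p$, the form $Q$ vanishes on $v\neq0$ only if the complex line through $v$ lies in $T_pZ\oplus\RR\nu$. By isotropy, this forces $J\nu\in T_pZ$ and $v\in\CC\nu$. By compactness, the following hold for $z\in W$ near $p$.
\begin{enumerate}[(Q1)]
\item $Q\ge c$ wherever the component of $J\nu$ along $T_pZ$ has length at most $2/3$.
\item $Q+\|\theta\|^2\ge c$ if $\theta$ is dual to $\nu+a+o(1)$, with $a$ in a bounded subset of $T_pZ$.
\end{enumerate}
In (Q1), $J$ denotes the complex structure of $T_pW$, extended by zero to $\RR^N$.

\begin{lem}[Adapted distance]\label{lem:rho}
Near $p$ and off $Z$, there is a supported function $\rho$ with
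\[
\rho=d(1+o(1)),\qquad\nabla\rho=\nu+o(1),\qquad\Lv\rho\ge\frac{Q}{2d}-C\quad\text{off }K.
\]
\end{lem}
\begin{proof}
Let $f^\flat$ be an adapted $C^{1,1}$ extension of $f|_Z$. By \eqref{eq:f}, the function $f-f^\flat$ equals $\frac12d^2\log(1/d)+O(d^2)$ and has gradient $d\log(1/d)\nu+O(d)$. Define a small $\rho_0>0$ by $\frac12\rho_0^2\log(1/\rho_0)=f-f^\flat$. It is supported, being a smooth increasing function of $f-f^\flat$. The chain rule and \eqref{eq:f} give
\[
\rho_0=d(1+o(1)),\qquad\nabla\rho_0=\nu+o(1),\qquad\Hess\rho_0\ge\Pi/d-o(1/d).
\]
At $z\in K\setminus Z$, the tangent space of the stratum contains $\nabla\rho_0$, and nearly contains $T_pZ$ by Whitney's condition (a). By isotropy, the component of $J\nu$ along $T_pZ$ is $o(1)$ at such points.

Let $\chi$ be a cutoff function of the length of this component, equal to $1$ below $1/3$ and to $0$ above $2/3$. Then $|\nabla^k\chi|\le Cd^{-k}$. Set $\rho=d+\chi(\rho_0-d)$. It equals $\rho_0$ near $K\setminus Z$. On $\supp\chi$, the error $o(1/d)$ is absorbed by (Q1). Elsewhere $\rho=d$, and $\Hess d=\Pi/d+O(1)$.
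\end{proof}

\subsection{A maximum principle}
Let $N$ be a closed coordinate ball centered on $K$. By \eqref{eq:blowup}, we can take it so small that $f$ is strictly plurisubharmonic off $K$ near $N$. Let $Y\subset N$ be compact, let $\widehat Y$ be its polynomial hull, and let $E$ be the closure of $\widehat Y\setminus K$. Rossi's local maximum principle \cite{Stout} says that a smooth strictly plurisubharmonic function has no local maximum on $\widehat Y$ at a point outside $Y$. We extend this to the points of $K$.

\begin{lem}[Maximum principle]\label{lem:max}
Let $O$ be open with $O\cap Y\subset K$. Let $u$ be supported on $O$ and plurisubharmonic on $O\setminus K$. Then, for $\eps>0$, the restriction of $u+\eps f$ to $E$ has no local maximum in $O$. Consequently, if $u$ is continuous on $\bar O$, its maximum on $E\cap\bar O$ is attained on $\partial O$.
\end{lem}
\begin{proof}
The second statement follows from the first by letting $\eps\to0$. Rossi's principle gives the first at points off $K$. Suppose there is a local maximum at a point $p$ of a stratum $Z$. By descending induction on $\dim Z$, we may use the lemma on open sets near $p$ that are disjoint from $Z$.

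Let $\xi$ be a $T_pZ$-valued map with adapted $C^{1,1}$ components, equal on $Z$ to the tangential part of $z-p$. Let $a=\nabla(u+\eps f)(p)\in T_pZ$. Then $|z-p|^2$ is comparable to $|\xi|^2+\rho^2$, and $a\cdot(z-p)=a\cdot\xi+O(|z-p|^2)$. Put $w=-a\cdot\xi+C_1|\xi|^2$, with $C_1$ large. By \eqref{eq:flower}, for every $A$ we have
\begin{equation}\label{eq:w}
w\ge|\xi|^2+2A\rho^2\qquad\text{on $E$, sufficiently near $p$.}
\end{equation}

\emph{Step 1: $\rho\le Cw$ on $E$ near $p$.} By Lemma \ref{lem:rho} and (Q2), we have $\Lv\rho\ge-C$ and $\Lv(\rho^2)\ge c$, while $\Lv w$ is bounded. Fix $A$ so that
\[
u_1=-w+A\rho^2+\eta\rho
\]
is plurisubharmonic off $K$ for all $0<\eta\le1$. Fix a closed ball about $p$ on which \eqref{eq:w} holds. For small $\eta$, we have $u_1\le0$ at the points of $E$ that lie on its boundary or on $Z$. The inductive hypothesis, applied to the ball minus $Z$, gives $u_1\le0$ on $E$ in the ball. So $\rho\le w/\eta$ there.

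\emph{Step 2: $\rho=0$ on $E$ near $p$.} On the set $\{0<\rho<2w/\eta\}$, put $\gamma=\rho/w$ and $\theta=w\,d\gamma=d\rho-\gamma\,dw$. The form $\theta$ is dual to $\nu+\gamma a+o(1)$. Expanding $\Lv(\gamma w)=\Lv\rho$ gives, on unit vectors,
\[
w^2\big(\Lv\gamma+A'\|d\gamma\|^2\big)\ge\frac\eta5\,Q+A'\|\theta\|^2-C\|\theta\|-Cw .
\]
By (Q2), the right side is at least $c$ near $p$ if $A'$ is large. So $\Lv e^{A'\gamma}\ge c/w^2$.

Let $\psi(t)=\sqrt{1+t^2}-1$. The Levi form of $\psi(\log(w/s))$ is at most $C/w^2$, uniformly in $s>0$. Hence, for a small $\mu>0$ independent of $s$, the supported function
\[
u_2=e^{A'\gamma}-1-\mu\,\psi(\log(w/s))
\]
is plurisubharmonic off $K$.

Fix a small $w_0>0$ and take $w_1\ll s\ll w_0$. Apply the inductive hypothesis on the set $\{0<\rho<2w/\eta,\ w_1<w<w_0\}$ near $p$. By \eqref{eq:w} and Step 1, its boundary meets $E$ only in $Z$, in $\{w=w_0\}$ and in $\{w=w_1\}$. On all three $u_2\le0$, because $\gamma$ is bounded and vanishes on $Z$. So $u_2\le0$ on the part of $E$ in this set, and therefore $\gamma=0$ on $E\cap\{w=s\}$.

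This holds for all small $s$, and by \eqref{eq:w} the only nearby point of $E$ with $w\le0$ is $p$. Thus $E\subset Z$ near $p$. This is impossible, since $E\setminus K$ is dense in $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stein}]
First take $Y=K\cap N$ and $u=0$. Then $f$ has no maximum on $E$, so $E$ is empty and $K\cap N$ is polynomially convex.

Let $N'$ be a smaller concentric ball. Choose an adapted $C^{1,1}$ function $b$ such that the values of $f-b$ on $N'$ exceed all of its values on $\partial N$. By \eqref{eq:blowup}, $f-b$ is plurisubharmonic off $K$ in a neighborhood $T$ of $K\cap N$. Now take $Y=(K\cap N)\cup(\bar\Omega\cap\partial N)$. As $K\cap N$ is polynomially convex, $\widehat Y\subset T$ when the neighborhood $\Omega$ of $K$ is small. By Lemma \ref{lem:max}, the maximum of $f-b$ on $E$ is attained on $\partial N$. So $E$ misses $N'$, that is, $\widehat Y\cap N'\subset K$.

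Given $V$, there is therefore a smooth plurisubharmonic function $\ge0$ on the chart that vanishes near $Y$ and is positive on $N'\setminus V$. It extends by zero from $N\cap\Omega$ to $\Omega$. Cover $K$ by the interiors of finitely many balls $N'$, add these functions, and shrink $\Omega$ independently of $V$. We obtain a plurisubharmonic function $u_V$ near $\bar\Omega$ that vanishes on $K$ and is positive on $\bar\Omega\setminus V$.

It remains to find one smooth strictly plurisubharmonic function $u_0<0$ near $K$, since $u_0+Cu_V$ then has the required properties. Each local function $f$ is $C^1$, with Hessian bounded below off $K$, and almost every line meets $K$ in a finite set. So $f$ is semiconvex. By \eqref{eq:blowup}, its mollifications have arbitrarily large Levi form near $K$, while they stay bounded in $C^1$. Patching them with a fixed partition of unity and subtracting a constant gives $u_0$.
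\end{proof}

\section{Model geometry}\label{sec:model}

We now assume (A). A \emph{Lagrangian chart} is a small coordinate ball $D\subset X$, with $J_{A_*}$-holomorphic $\CC^r$-valued functions $q,p$ on $D\times\{|\zeta|<c\}$ such that $\Theta_{A_*}\equiv dp\wedge dq$. We write $q_0,p_0$ for their values at $\zeta=0$, and $\Lambda=\{p_0=0\}$. By Darboux's theorem with a parameter, every isotropic complex submanifold of $X$ lies locally in such a $\Lambda$.

\begin{prop}[Extension]\label{prop:ext}
Let $S\subset F$ and $B\subset F\cap\Lambda$ be compact subanalytic sets, and put $K=S\cup B$. Let $\varphi$ be a marked solution near $S$. Let $\hat\varphi$ be a smooth function near $K$, equal to $\varphi$ near $S$, such that $\omega_\Lambda=(\omega_0+dd^c\hat\varphi)|_\Lambda$ is positive near $B$.

Then there are marked solutions $\varphi_\delta$ near $K$ with the following property. As $\delta\to0$, the first and second derivatives of $\varphi_\delta-\hat\varphi$ tend to zero uniformly on $S$, and those of $(\varphi_\delta-\hat\varphi)|_\Lambda$ tend to zero uniformly on $B$.
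\end{prop}

The set $S$ may be empty. The proof occupies \S\S\ref{sec:approx}--\ref{sec:lines}. Let $U$ be a neighborhood of $S$ on which the marked solution is defined and $\hat\varphi=\varphi$. In \S\ref{sec:approx}, we shrink $U$ around $S$, and $\Lambda$ around $B$, finitely many times without comment. ``Flat'' means vanishing to infinite order.

\subsection{The approximate twistor space}\label{sec:approx}

We first extend the marking over $\Lambda$. The underdetermined equation below is solved by Nash's method, as in \cite{Gro}.

\begin{lem}[Discs]\label{lem:discs}
The restrictions of $m$ and $f$ to $\Lambda\cap U$ extend to a map $s$ and a function $f=O(|\zeta|^2)$ on $\Lambda\times\{|\zeta|<\eps_1\}$, for some $\eps_1>0$. Here $s(x,0)=(x,0)$, each $s(x,\cdot)$ is $J_{A_*}$-holomorphic, and
\begin{equation}\label{eq:s}
s^\star A_*\equiv4\zeta\,\partial\hat\varphi|_\Lambda+df .
\end{equation}
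\end{lem}
\begin{proof}
Write $\omega_0=dd^c\varphi_0$ on the chart. Then $\theta=p_0\,dq_0+2i\zeta\,d^c\varphi_0+\zeta^2\,\overline{p_0\,dq_0}$ satisfies $d\theta\equiv\varpi_0$. Hence
\begin{equation}\label{eq:k}
\theta+A_*\equiv p\,dq+dk
\end{equation}
for a function $k$ vanishing on $\zeta=0$. The $d\bar\zeta$ component shows that $\partial_{\bar\zeta}k=0$ on $\Lambda\times\{0\}$.

Let $k_s$ be the integral of $\theta$ along the geodesic from $x$ to $s(x,\zeta)$. It is $O(|\zeta|^2)$, since $\theta$ vanishes on $\Lambda\times\{0\}$. By Cartan's formula, \eqref{eq:s} is equivalent to
\[
s^*(p\,dq)-dG\equiv\zeta\,\vartheta,\qquad G=f-k\circ s+k_s,\qquad\vartheta=(2i\,d^c\varphi_0+4\partial\hat\varphi)|_\Lambda .
\]
The condition $f=O(|\zeta|^2)$ becomes $G=-\zeta\,\partial_\zeta k+O(|\zeta|^2)$. When the discs $s(x,\cdot)$ are holomorphic, the $d\bar\zeta$ component of the equation says that $G$ is holomorphic in $\zeta$.

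Write $q\circ s=Q$, $p\circ s=\zeta P$ and $G=\zeta H$. We thus seek $e=(Q,P,H)$, smooth on $\Lambda$ and holomorphic in $\zeta$, with
\[
\mathcal P(e):=P\,d_\Lambda Q-d_\Lambda H=\vartheta,\qquad Q|_{\zeta=0}=q_0,\qquad H|_{\zeta=0}=H_0:=-\partial_\zeta k|_{\zeta=0}.
\]
Differentiating \eqref{eq:k} in $\zeta$ gives $\vartheta+dH_0=(\partial_\zeta p)\,dq_0+4\partial\hat\varphi$ on $\Lambda$. This is a $(1,0)$-form, so it equals $P_0\,dq_0$ for a unique $P_0$. So at $\zeta=0$ there is a unique solution $e_0=(q_0,P_0,H_0)$ on all of $\Lambda$. Over $U$, the marking gives a solution $e_m$ extending it.

Put $\zeta=\eps_1w$ with $|w|\le1$, and $e'=e_0+\chi(e_m-e_0)$, where $\chi$ is supported in $U$ and equals $1$ near $S$. Let $\chi'$ be compactly supported in $\Lambda$ and equal to $1$ near $B$. The error $\chi'(\vartheta-\mathcal P(e'))$ vanishes at $w=0$. It is supported in the interior of a fixed compact smooth domain $R\subset\Lambda\setminus S$. As $\eps_1\to0$, it tends to $0$ and $e'$ tends to $e_0$ in $C^\infty$.

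Consider the map
\[
(y,u)\longmapsto\big(y,\ \mathcal P(y+u)-\mathcal P(y)\big)
\]
near $(e_0,0)$. All entries are smooth on $R\times\{|w|\le1\}$ and holomorphic in $w$. The second entries are moreover flat along $\partial R$ and vanish at $w=0$. By Fourier projection, these are tame direct summands of spaces of smooth functions on $R\times S^1$, so they are tame Fr\'echet spaces. For variations with $\dot H=P\dot Q$, the derivative of $\mathcal P$ is
\[
\dot P\,d_\Lambda Q-\dot Q\,d_\Lambda P .
\]
Since $dP_0\wedge dq_0=d\vartheta=2i\omega_\Lambda$ is nondegenerate, the components of $d_\Lambda Q$ and $d_\Lambda P$ form a complex coframe of $\Lambda$. So the derivative has a right inverse given by pointwise linear algebra. This inverse is smooth tame and preserves all of our side conditions.

A smooth tame map with a smooth tame family of right inverses is locally surjective \cite[III.1.1.3]{Ham}. Hence, for small $\eps_1$, there is a small $u$ with $\mathcal P(e'+u)-\mathcal P(e')=\chi'(\vartheta-\mathcal P(e'))$. Then $e'+u$ is a solution near $B$, and it equals $e_m$ near $S$.
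\end{proof}

\begin{lem}[Inner and middle parts]\label{lem:parts}
There are $\eps>0$, a neighborhood $N$ of $K$ containing $U\cup\Lambda$, and twistor forms
\[
A^-\ \text{ on }(N\times\{|\zeta|<2\eps\})\cup(U\times\CC),\qquad A^0\ \text{ on }N\times\{\eps/2<|\zeta|<2/\eps\}
\]
with the following properties.
\begin{enumerate}[(i)]
\item Both equal $A_\varphi$ over $U$, and $A^0$ is real.
\item For $|\zeta|$ near $\eps$, the difference $A^0-A^-$ is flat along $\Lambda\times\CC$.
\item For both forms, the curves $\{x\}\times\CC$ with $x\in\Lambda$ are holomorphic, and $\Theta$ restricts to $2i\zeta\omega_\Lambda$ on $\Lambda\times\CC$.
\item Near $\zeta=0$, we have $A^-\sim(\Psi^-)^\star A_*$ for a map $\Psi^-$ equal to the identity on $\zeta=0$. At $\zeta=0$, the identity $\iota_{\partial_\zeta\Psi^-}\sigma=4\partial\hat\varphi$ holds on $U$ and on $T\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
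\emph{The inner part.} Extend $s$ and $f$ smoothly to $\Psi^-$ and $f$ on a neighborhood of $K\times\{0\}$. We do this so that they agree with the marking over $U$, and so that $\Psi^-$ is the identity on $\zeta=0$. Put
\[
A^-\equiv(\Psi^-)^\star A_*-df-d(2\zeta\hat\varphi).
\]
For small $\zeta$ this is a twistor form. It equals $A_\varphi$ over $U$, so it extends to $U\times\CC$. It restricts to $A_{\hat\varphi}=2i\zeta\,d^c\hat\varphi$ on $\Lambda\times\CC$. Properties (iii) and (iv) for $A^-$ follow from Lemma \ref{lem:discs}, as in \eqref{eq:firstorder}.

Since $\omega_\Lambda$ is nondegenerate, $\Lambda$ is totally real of maximal dimension in each fiber with $\zeta\ne0$. So $\Lambda\times\CC^\times$ is a generic CR submanifold for $J_{A^-}$, and functions on $\Lambda$ are CR functions on it.

\emph{The middle part.} View $\Lambda$ as an open subset of $\RR^{2r}$. The potential $\varphi_0+\hat\varphi$ of $\omega_\Lambda$ is real-analytic on $\Lambda\cap U$, because hyper-K\"ahler metrics are. Approximate it closely in $C^3$ by a polynomial, with K\"ahler form $\omega'$. Moser's flow gives an embedding $\psi:\Lambda\to\RR^{2r}$ with $\psi^*\omega'=\omega_\Lambda$, which is real-analytic on $\Lambda\cap U$. Extend $\omega'$ holomorphically to $\CC^{2r}$.

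We extend $\psi$ to a $\CC^{2r}$-valued map $\Psi^0$ near $\Lambda\times\{\eps/2\le|\zeta|\le2/\eps\}$, with $\Psi^0\circ\tau=\overline{\Psi^0}$. An extension $\Psi$ is a local diffeomorphism on each fiber exactly when the pairing
\[
b_\Psi(v,w)=\omega'(\Imag d\Psi(v),d\psi(w)),\qquad v\in TX/T\Lambda,\quad w\in T\Lambda,
\]
is perfect. If $\dbar\Psi=0$ along $\Lambda$ for $J_{A^-}$, then $b_\Psi=\Imag(\Theta_{A^-}/2i\zeta)$. We use three extensions.
\begin{enumerate}[(a)]
\item Over $U$, take the holomorphic extension. It is $\tau$-equivariant by uniqueness, and has $b_\Psi=-\frac12(1+|\zeta|^2)\Real(\sigma/\zeta)$.
\item For $\eps/2\le|\zeta|\le2\eps$, take an extension whose $\dbar$ is flat along $\Lambda$ and which equals (a) over $U$. As $\Theta_{A^-}=\sigma+O(|\zeta|)$ on fibers, its pairing differs from the formula in (a) by a relative error $O(\eps)$. Use its reflection near $|\zeta|=1/\eps$.
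\item Elsewhere, take any equivariant extension whose pairing is the formula in (a).
\end{enumerate}
Patch these by a $\tau$-invariant partition of unity, keeping (a) over $U$ and (b) for $|\zeta|\le3\eps/2$. For small $\eps$, the resulting map $\Psi^0$ has a perfect pairing.

The form $\Theta^0=2i\zeta\,(\Psi^0)^*\omega'$ is the pullback of a relative holomorphic symplectic form by a local diffeomorphism. Modulo $d\zeta$, the difference $\Theta^0-\Theta_{A_{\hat\varphi}}$ is closed, restricts to zero on $\Lambda\times\CC$, and vanishes over $U$. Apply to it the homotopy operator of a tubular neighborhood of $\Lambda$, and add the result to $A_{\hat\varphi}$. This gives a twistor form $A^0$ with $\Theta_{A^0}\equiv\Theta^0$, satisfying (i) and (iii).

\emph{Comparison.} Let $|\zeta|<3\eps/2$. Up to flat terms, $\Theta^0$ is a relative $(2,0)$-form for $J_{A^-}$ whose coefficients have flat $\dbar$. By (iii), it agrees with $\Theta_{A^-}$ at the points of the generic submanifold $\Lambda\times\CC$. So the difference is flat there. Since $A^0-A^-$ restricts to zero on $\Lambda\times\CC$, the homotopy formula gives $A^0-A^-\equiv dh+\text{flat}$, with $h=0$ over $U$. Cut $h$ off in $|\zeta|$ away from $\eps$, and add its differential to $A^-$. This gives (ii).
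\end{proof}

\subsection{Gluing along a variable contour}\label{sec:glue}

Choose subanalytic open sets with $S\subset U_0\Subset U_1\Subset U$. Choose a smooth function $\lambda:X\to[\eps,1]$, equal to $1$ on $U_1$ and to $\eps$ outside a compact subset of $U$. Our contour is
\[
\Sigma=\{(x,\zeta):x\in K,\ |\zeta|=\lambda(x)\}.
\]
Define $\Sigma'$ in the same way, with $\Lambda$ in place of $K$. Away from $S$, we have $\Sigma\subset\Sigma'$. Both $A^-$ and $A^0$ are defined near $\Sigma$. Their difference vanishes over $U$ and is flat along $\Sigma'$.

\begin{lem}[Thin Stein neighborhoods]\label{lem:thin}
Fix one of the complex structures $J_{A^-}$, $J_{A^0}$. For small $\delta>0$, there are strictly plurisubharmonic functions $u_\delta$ on a fixed neighborhood $V$ of $\Sigma$, increasing as $\delta\downarrow0$, such that:
\begin{enumerate}[(i)]
\item $u_\delta\le-2c_0$ on $\Sigma$ for a fixed $c_0>0$, and $u_\delta$ is $C/\delta$-Lipschitz;
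\item $\{u_\delta<0\}$ is relatively compact in $V$, and its part outside $U_1\times\CC$ lies within $\sqrt\delta$ of $\Sigma'$.
\end{enumerate}
\end{lem}
\begin{proof}
Over $\bar U_1$, the contour is $(K\cap\bar U_1)\times S^1$ in the twistor space of $\varphi$. For $|\zeta|=1$, the K\"ahler form of the fiber is a combination of $\Real\sigma$ and $\Imag\sigma$. So, by Lemma \ref{lem:iso}, this set is isotropic for the product metric, and Proposition \ref{prop:stein} applies to it. Let $\Omega$ be the resulting neighborhood.

The manifold $\Sigma'$ is totally real, because it is a hypersurface in $\Lambda\times\CC^\times$ transverse to the complex tangent lines. Let $\eta_0$ be $\dist(\cdot,\Sigma')^2$ plus a smooth non-negative function with zero set $\Sigma$. It is strictly plurisubharmonic near the part of $\Sigma$ outside $U_0\times\CC$.

Let $\chi_0,\chi_1$ be cutoff functions supported in $U_1$, with $\chi_0=1$ near $\bar U_0$ and $\chi_1=1$ near $\supp\chi_0$. For small $\mu>0$ and a thin neighborhood $V$ of $\Sigma$, the function $\eta=\max(\eta_0-\mu\chi_0,0)$ extends by zero over $U_0$ to a plurisubharmonic function near $\bar V$. It equals $\eta_0$ off $\supp\chi_0$. We may assume that the part of $\bar V$ over $\supp\chi_1$ lies in $\Omega$.

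Take $u$ from Proposition \ref{prop:stein}, positive on $\Omega\cap\partial V$, and set
\[
u_\delta=\chi_1u-(1-\chi_1)+\eta/\delta .
\]
Near $\supp\chi_0$, this is $u+\eta/\delta$, which is strictly plurisubharmonic and is positive on $\partial V$. Elsewhere the term $\eta_0/\delta$ gives both properties when $\delta$ is small. The remaining claims are immediate.
\end{proof}

Below, $O(\delta^\infty)$ means that every $C^k$ norm is $O(\delta^n)$ for all $n$.

\begin{lem}[Exact gluing map]\label{lem:glue}
On the $c\delta$-neighborhood of $\Sigma$, there is a map $g=\mathrm{id}+O(\delta^\infty)$ with $g^\star A^-\sim A^0$.
\end{lem}
\begin{proof}
We work in the complex structure $J_{A^0}$. The sets $\{u_\delta<-t\}$, for $c_0/2\le t\le c_0$, are Stein and lie in a fixed compact subset of a fixed Stein manifold. So H\"ormander's theorem solves $\dbar$ on them in $L^2$ with a uniform constant. By Lemma \ref{lem:thin}(i), they contain a $c\delta$-neighborhood of $\Sigma$, and the boundaries for two fixed values of $t$ are at least $c\delta$ apart. Interior estimates therefore lose only powers of $\delta$. Thus a $\dbar$-closed $(0,1)$-form of size $O(\delta^\infty)$ has a primitive of size $O(\delta^\infty)$, after increasing $t$ slightly. We increase $t$ finitely many times.

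On these sets $A^0-A^-=O(\delta^\infty)$, by Lemma \ref{lem:thin}(ii). Embed a fixed $J_{A^-}$-Stein neighborhood of $\Sigma$ in $\CC^n\times\CC$ by a map $(j,\zeta)$. There is a holomorphic retraction onto its image that commutes with $\zeta$ \cite[\S3.3]{For}. Since $\dbar j=O(\delta^\infty)$, we can correct $j$ by $O(\delta^\infty)$ to a holomorphic map, and then retract. This gives $g_1=\mathrm{id}+O(\delta^\infty)$, holomorphic from $J_{A^0}$ to $J_{A^-}$.

The form $a=g_1^\star A^--A^0$ is $O(\delta^\infty)$, and $da\equiv g_1^*\Theta_{A^-}-\Theta_{A^0}$ has type $(2,0)$ modulo $d\zeta$. So $\dbar a^{0,1}=0$. Solve $\dbar h=a^{0,1}$. Then $b=a-dh$ is a relative holomorphic $1$-form of size $O(\delta^\infty)$, and $g_1^\star A^-\sim A^0+b$.

Finally we use Moser's argument. Define holomorphic vector fields $v_t$, tangent to the fibers, by $\iota_{v_t}(\Theta_{A^0}+t\,db)\equiv-b$. Their flow satisfies $h_t=\mathrm{id}+O(\delta^\infty)$. By \eqref{eq:star}, $h_1^\star(A^0+b)\sim A^0$. Take $g=g_1\circ h_1$.
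\end{proof}

\begin{constr}[The twistor space]\label{constr}
Write $g^\star A^-\equiv A^0+dh$. Let $N_\delta$ be the $c_1\delta$-neighborhood of $K$, with $c_1$ small. Let $\chi$ be a cutoff function of $(|\zeta|-\lambda(x))/(c_1\delta)$, equal to $0$ below $-2$ and to $1$ above $-1$. Let $\tilde g$ be the geodesic interpolation, with parameter $\chi$, between the identity and $g$. Over $N_\delta$, define
\[
A\equiv\begin{cases}\tilde g^\star A^--d(\chi h)&\text{for }|\zeta|\le\lambda(x),\\ A^0&\text{for }\lambda(x)\le|\zeta|\le1/\lambda(x).\end{cases}
\]
The two formulas agree near $|\zeta|=\lambda(x)$. We extend $A$ to larger $|\zeta|$ by reality.
\end{constr}

The result is a real twistor form. It makes $N_\delta\times\PP^1$ a space of the kind in Theorem \ref{thm:HKLR}, with $A$ regarded as $\OO(2)$-valued. For $|\zeta|\le\lambda(x)$, we have $\Theta_A\equiv\Theta_{A^-}+O(\delta^\infty)$. In particular, $J_A$ is bounded in every $C^k$, uniformly in $\delta$.

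\subsection{Twistor lines}\label{sec:lines}

Let $x\in U\cup\Lambda$. The structures $J_{A^-}$ and $J_{A^0}$, and the reflection of $J_{A^-}$, agree to infinite order where they meet on $\{x\}\times\PP^1$. So this sphere has a holomorphic normal bundle $\mathcal N_x$, independent of $\delta$.

\begin{lem}[Normal bundle]\label{lem:normal}
$\mathcal N_x\cong\OO(1)^{2r}$.
\end{lem}
\begin{proof}
This is clear over $U$. For $x\in\Lambda$, we argue as in \cite{Feix,May}. The spheres over $\Lambda$ are all holomorphic, so we get a holomorphic map $(T_x\Lambda\otimes\CC)\otimes\OO\to\mathcal N_x$. It is an isomorphism over $\CC^\times$. It kills $T^{0,1}_x\Lambda$ at $0$ and $T_x^{1,0}\Lambda$ at $\infty$. It therefore induces a map
\[
T^{0,1}_x\Lambda\otimes\OO([0])\ \oplus\ T^{1,0}_x\Lambda\otimes\OO([\infty])\longrightarrow\mathcal N_x
\]
which is generically invertible. The symplectic form shows that $\deg\mathcal N_x=2r$, so this map is an isomorphism.
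\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
\emph{The lines.} For $x$ near $K$, we seek a $J_A$-holomorphic section $\zeta\mapsto x+u(\zeta)$, written in a chart, with $u(-1/\bar\zeta)=u(\zeta)$ and $u(0)=0$. This is a quasilinear Cauchy--Riemann equation for $u\in C^{1,1/2}(\PP^1)$. It is defined for $|u|<c\delta$, and its coefficients are bounded in every $C^k$, uniformly in $\delta$.

For $x\in U\cup\Lambda$, the function $u=0$ solves it up to $O(\delta^\infty)$. Up to $O(\delta^\infty)$, the linearization is the operator $\dbar$ on real sections of $\mathcal N_x$ vanishing at $0$. This operator is invertible by Lemma \ref{lem:normal}: we have $H^1(\mathcal N_x)=0$, and evaluation at $0$ is an isomorphism on real holomorphic sections. By compactness, the inverse is uniformly bounded near $K$.

The contraction principle now gives a unique solution $u_x$ of norm less than $c\delta$, for all $x$ close enough to $K$. It depends smoothly on $x$, and its normal bundle is again $\OO(1)^{2r}$. For $x\in K$, the solution and its derivatives along $U\cup\Lambda$ are $O(\delta^\infty)$.

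\emph{The metric.} Put $\Psi(x,\zeta)=(x+u_x(\zeta),\zeta)$. By Theorem \ref{thm:HKLR},
\[
\Psi^*\Theta_A\equiv\sigma+2i\zeta\omega_\delta+\zeta^2\bar\sigma
\]
defines a pseudo-hyper-K\"ahler structure near $K$. At points of $S$, the form $\omega_\delta$ tends to $\omega_0+dd^c\varphi$, so it is positive for small $\delta$. At points of $B$, its restriction to $\Lambda$ tends to $\omega_\Lambda>0$. Since $\Lambda$ is Lagrangian for $\sigma$, a second complex structure of the triple maps $T\Lambda$ isometrically onto its orthogonal complement. So the metric is positive definite along $K$, and hence near $K$.

\emph{The marking.} Write $\Psi^\star A\equiv a+e\,d\bar\zeta$, where $a$ is a family of $1$-forms on $X$. Its differential is $2i\zeta(\omega_\delta-\omega_0)$ modulo $d\zeta$, so $\partial_{\bar\zeta}a=d_Xe$. Since $H^1(\PP^1,\OO(2))=0$, we can remove $e$ by subtracting an exact form, compatibly with the real structure. Then $a$ is holomorphic in $\zeta$, so
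\[
\Psi^\star A\sim a_0+2i\zeta a_1+\zeta^2\bar a_0,\qquad a_1\text{ real}.
\]
By Lemma \ref{lem:parts}(iv), the restriction of $A$ to $\zeta=0$ is exact. So $a_0$ is exact, and $\Psi^\star A\sim2i\zeta a_1$.

Near $\zeta=0$, the map $m_\delta=\Psi^-\circ\Psi$ therefore satisfies $m_\delta^\star A_*\equiv2i\zeta a_1+dh$ for some $h$. Evaluating at $\zeta=0$ shows that $\partial_{\bar\zeta}h=0$ there, and that we may take $h=0$ there. Write $\partial_\zeta h|_{\zeta=0}=2\varphi_\delta+2iv$, with $\varphi_\delta$ and $v$ real. Differentiating in $\zeta$ gives
\[
\iota_{\partial_\zeta m_\delta}\sigma=2ia_1+2\,d\varphi_\delta+2i\,dv .
\]
The left side has type $(1,0)$ and $a_1$ is real. This forces $a_1=d^c\varphi_\delta-dv$. Hence $\omega_\delta=\omega_0+dd^c\varphi_\delta$, and \eqref{eq:marked} holds with $f=h-2\zeta(\varphi_\delta+iv)=O(|\zeta|^2)$.

Finally, \eqref{eq:firstorder} expresses $\partial\varphi_\delta$ through $\partial_\zeta m_\delta=\partial_\zeta\Psi^-+\partial_\zeta u_x$. The stated convergence follows from Lemma \ref{lem:parts}(iv) and the estimate for $u_x$.
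\end{proof}

\subsection{Induction over the strata}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to show that (A) gives a marked solution near $F$. Choose compact analytic sets $F=F_r\supset\dots\supset F_{-1}=\emptyset$ such that $F_k\setminus F_{k-1}$ is a complex manifold of pure dimension $k$, or is empty. Suppose there is a marked solution near $F_{k-1}$, and put $Z=F_k\setminus F_{k-1}$.

Call an open set $\mathcal V\subset F_k$ containing $F_{k-1}$ \emph{good} if it has the following property. For every compact $K'$ with $F_{k-1}\subset K'\subset\mathcal V$, there are a marked solution $\varphi$ near $K'$ and a function $\varphi_Z$ on $Z$, equal to $\varphi$ near $K'$, with $\omega_0|_Z+dd^c\varphi_Z>0$. We show that $F_k$ is good.

\emph{Some neighborhood of $F_{k-1}$ is good.} Near $F$ there is a function $\ell$, smooth off $F_{k-1}$ and tending to $-\infty$ along it, with $\omega_0+dd^c\ell>0$ \cite[Lemma 2.1]{DP}. Let $\varphi$ be the given solution. For large $C$, the regularized maximum of $\varphi$ and $\ell+C$ equals $\ell+C$ near the boundary of a fixed neighborhood of $F_{k-1}$. It therefore extends over $F$. It equals $\varphi$ near $F_{k-1}$, and we take $\varphi_Z$ to be its restriction to $Z$.

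\emph{If $\mathcal V$ is good, so is $\mathcal V\cup\mathcal D$, for any small ball $\mathcal D\Subset Z$.} Choose a Lagrangian chart containing $\bar{\mathcal D}$, in which $q_0=(q',q'')$ and $Z=\{p_0=0,\ q''=0\}$. Given $K'\subset\mathcal V\cup\mathcal D$, choose compact subanalytic sets $S\subset\mathcal V$ and $B\subset\mathcal D$ whose interiors in $F_k$ cover $K'$. Let $\varphi$ and $\varphi_Z$ be the functions provided for $S$.

Let $\chi$ equal $1$ near $S$, with support where $\varphi$ is defined and agrees on $Z$ with $\varphi_Z$. Let $\chi'\ge0$ vanish near $S$ and equal $1$ on $\supp(1-\chi)$. Near $B$, set
\[
\hat\varphi=\chi\varphi+(1-\chi)\,\varphi_Z(q')+C\chi'\,|q''|^2,
\]
and set $\hat\varphi=\varphi$ near $S$. This function restricts to $\varphi_Z$ on $Z$. For large $C$, it satisfies the hypothesis of Proposition \ref{prop:ext}. Let $\varphi_\delta$ be the resulting marked solutions near $K=S\cup B$.

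Any two points of a component of $K$ are joined by a subanalytic path in $K$ of uniformly bounded length. So, after adding a constant on each component, $(\varphi_\delta-\varphi_Z)|_Z\to0$ in $C^2$ on compact subsets of $K\cap Z$. Let $\chi''$ equal $1$ near $K'$, with support in the interior of $K$ in $F_k$. Then $\supp d\chi''$ is compact in $Z$. Hence, for small $\delta$, the function $\varphi_Z+\chi''(\varphi_\delta-\varphi_Z)$ defines a K\"ahler form on $Z$. It equals $\varphi_\delta$ near $K'$, as required.

Finitely many balls cover the rest of $F_k$, so $F_k$ is good. In particular, there is a marked solution near $F_k$. By induction on $k$, there is one near $F$.
\end{proof}

Theorem \ref{thm:poisson} now follows from Proposition \ref{prop:poisson}.

\appendix
\section{Functions adapted to a stratification}\label{sec:app}

Let $K\subset\RR^N$ be a compact subanalytic set. After rescaling, $K$ lies in an open ball of diameter $1$, on which all of our functions are defined. By convention, the distance to the empty set is $1$. The term \emph{adapted} and the notation $\pi,d,\nu,P^\perp$ are as in \S\ref{sec:stein}.

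\begin{prop}\label{prop:adapted}
There is an analytic stratification of $K$, satisfying Whitney's condition (a), with the following properties.
\begin{enumerate}[(a)]
\item Every smooth function is a uniform limit of adapted $C^{1,1}$ functions.
\item Every germ of a $C^{1,1}$ function on a stratum is the restriction of an adapted $C^{1,1}$ function.
\item There is an adapted function $f$ such that, near each point of each stratum $Z$, the restriction $f|_Z$ is $C^{1,1}$ and \eqref{eq:f} holds.
\end{enumerate}
\end{prop}

We use a Lipschitz stratification in the sense of Mostowski \cite{Mos}, which exists by Parusi\'nski's theorem \cite{Par}. It is a filtration $\emptyset=S_{-1}\subset S_0\subset\dots\subset K$ by compact subanalytic sets, with $S_j\setminus S_{j-1}$ an analytic $j$-manifold or empty. It has the following extension property \cite[\S1]{Par}. A vector field is called \emph{tangent} if it is tangent to the strata, and its \emph{norm} is its supremum plus its Lipschitz constant.
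\begin{enumerate}
\item[(E)] If $T$ is compact and $S_{j-1}\subset T\subset S_j$, then a tangent vector field on $T$ of norm at most $1$ extends to a tangent vector field on $K$ of norm at most $C$.
\end{enumerate}
Write $d_j=\dist(\cdot,S_j)$, and let $P_x$ be the projection onto the tangent space of the stratum at $x$. Apply (E) to a field that vanishes on $S_{j-1}$ and has a prescribed value at one point $z\in S_j\setminus S_{j-1}$. This gives
\begin{equation}\label{eq:angle}
|P_x^\perp P_z|\le C|x-z|/d_{j-1}(z)\qquad(x\in K).
\end{equation}
This implies condition (a). For $x\in S_j\setminus S_{j-1}$, it gives the same bound for $|P_x-P_z|$.

\begin{lem}\label{lem:eta}
For each $n$, there is a constant $C$ such that any $x_1,\dots,x_n\in K$ carry tangent vectors $\eta_1,\dots,\eta_n$ with $|\eta_i|\le C$ and
\[
\Big|\eta_i-\eta_l-\log\frac1{|x_i-x_l|}\,(x_i-x_l)\Big|\le C|x_i-x_l| .
\]
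\end{lem}
\begin{proof}
We use rectilinearization and monomialization \cite[Theorems 0.2 and 4.4, Lemma 4.7]{BM}. They show that a product of $n$ strata is a finite union of sets $\Phi((0,1)^k)$. Here $\Phi$ is analytic near $[0,1]^k$, and each $\Phi_i-\Phi_l$ is either zero or a monomial $t^\beta$ times a nowhere vanishing vector. The bounded vector field $\sum_at_a\log(1/t_a)\,\partial_{t_a}$ multiplies $t^\beta$ by $\log(1/t^\beta)$. Its image under $d\Phi$ has the required property.
\end{proof}

\begin{constr}[The function $g$]\label{constr:g}
By \eqref{eq:angle}, each $z\in S_j\setminus S_{j-1}$ lies on a \emph{sheet}. This is a graph contained in $S_j$, over the tangent disc of radius $c\,d_{j-1}(z)$, with second derivatives at most $C/d_{j-1}(z)$. Different sheets may be very close to each other, so we treat them one at a time.

Cover $S_j\setminus S_{j-1}$ by closed Whitney balls of radius $c'd_{j-1}$, with $c'\ll c$. Color them with finitely many colors, so that balls of one color remain disjoint when enlarged to radius $c\,d_{j-1}$. By subanalyticity, the intersection of $S_j$ with a ball has a uniformly bounded number of components. We call these components \emph{pieces}, and we fix a sheet containing each piece. Adjoin the pieces to $S_{j-1}$ in finitely many rounds, each using balls of one color and at most one piece in each ball. Doing this for all $j$ refines the filtration to a finite chain of compact sets
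\[
\emptyset=T_0\subset T_1\subset\dots\subset T_n=K .
\]

Let $D_\alpha=\dist(\cdot,T_\alpha)$. Using regularized distances \cite[Ch.~VI]{Stein}, choose $L_\alpha\ge0$, smooth off $T_\alpha$, with
\[
L_\alpha=\log(D_{\alpha-1}/D_\alpha)+O(1),\qquad|\nabla^kL_\alpha|\le CD_\alpha^{-k}\quad(k=1,2),
\]
and with $L_\alpha=0$ unless $D_{\alpha-1}/D_\alpha$ exceeds a large constant. On the support of $L_\alpha$, there is a unique nearby piece from round $\alpha$. Let $q_\alpha$ be half the squared distance to its sheet, and let $P_\alpha$ be the tangent projection at the nearest point of the sheet. Then $|\nabla q_\alpha|\le D_\alpha$ and $\Hess q_\alpha=P_\alpha^\perp+O(D_\alpha/D_{\alpha-1})$.

Put $g_\alpha=q_\alpha L_\alpha$, extended by zero, and $g=\sum_\alpha g_\alpha$. Each $g_\alpha$ is $C^1$ and is smooth off $T_\alpha$, where
\begin{equation}\label{eq:hessg}
\Hess g_\alpha=L_\alpha P_\alpha^\perp+O(1).
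\end{equation}
\end{constr}

\begin{lem}\label{lem:g}
Let $x\in K$, $x'\ne x$ and $t=|x'-x|$. Then, for some matrix $R$,
\[
\nabla g(x')-\nabla g(x)=\log(1/t)\,(x'-x)-P_xRP_x(x'-x)+O(t),
\]
with a uniform implied constant.
\end{lem}
\begin{proof}
Put $\ell_\alpha=\log\big(\max(D_{\alpha-1}(x),t)/\max(D_\alpha(x),t)\big)$, so that $\sum_\alpha\ell_\alpha=\log(1/t)$. We claim that
\begin{equation}\label{eq:term}
\nabla g_\alpha(x')-\nabla g_\alpha(x)=\ell_\alpha P_\alpha^\perp(x'-x)+O(t).
\end{equation}
Here $P_\alpha$ is taken at $x$ if $\ell_\alpha$ exceeds a large constant, and is replaced by $0$ otherwise.

If $D_\alpha(x)\ge2t$, integrate \eqref{eq:hessg} along the segment. Otherwise, for $z=x$ and $z=x'$, we have $D_\alpha(z)\le3t$ and $|L_\alpha(z)-\ell_\alpha|\le C+\log(3t/D_\alpha(z))$. Hence $\nabla g_\alpha(z)=\ell_\alpha\nabla q_\alpha(z)+O(t)$, where the first term can be dropped if $\ell_\alpha$ is bounded. The formula for $\Hess q_\alpha$ then gives \eqref{eq:term}.

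By \eqref{eq:angle}, $|P_x^\perp P_\alpha|\le Ce^{-\ell_\alpha}$. So $\ell_\alpha P_\alpha=\ell_\alpha P_xP_\alpha P_x+O(1)$. Summing \eqref{eq:term} proves the lemma, with $R=\sum_\alpha\ell_\alpha P_\alpha$.
\end{proof}

\begin{lem}[Correction]\label{lem:correct}
Let $u=\mu g+u_0$, where $\mu\in\{0,1\}$ and $u_0\in C^{1,1}$. Suppose that $\nabla u$ is tangent on $S_{j-1}$. Then there is a function $h\in C^{1,1}$, smooth off $K$, such that $\nabla(u+h)$ is tangent on $K$. It can be taken to vanish with its gradient on $S_{j-1}$, and to be arbitrarily small in $C^0$.
\end{lem}
\begin{proof}
We first show that $n(y)=P_y^\perp\nabla u(y)$ is Lipschitz on $S_j$. Let $y,y'\in S_j\setminus S_{j-1}$. Put $y_j=y$, and let $y_{i-1}$ be a nearest point of $S_{i-1}$ to $y_i$, for as long as $S_{i-1}$ is non-empty. Apply Lemma \ref{lem:eta} to the points $y_i$ and $y'$, and set $v=\nabla u-\mu\eta$ at these points.

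The vector $y_i-y_{i-1}$ is normal to the stratum at $y_{i-1}$. So Lemma \ref{lem:g} gives
\[
|v(y_i)-v(y_{i-1})|\le C|y_i-y_{i-1}|,\qquad|P_{y'}^\perp(v(y)-v(y'))|\le C|y-y'| .
\]
Also $v$ is bounded, and it is tangent at $y_i$ for $i<j$.

Suppose a tangent field of bounded norm equals $v$ at $y_{i-1}$, where $i<j$. Restrict it to $S_{i-1}$ and give it the value $v(y_i)$ at $y_i$. Its norm stays bounded, because $y_{i-1}$ is a nearest point, so (E) extends it to $K$. Starting from the zero field on the empty set, we obtain in this way a tangent field $V$ of bounded norm such that $e=v-V$ satisfies $|e(y)|\le Cd_{j-1}(y)$. Now $n=P^\perp e$ at $y$ and $y'$. So $|n(y)|\le Cd_{j-1}(y)$, and by \eqref{eq:angle}
\[
n(y)-n(y')=P_{y'}^\perp\big(e(y)-e(y')\big)+(P_{y'}-P_y)\,e(y)=O(|y-y'|).
\]
Thus $n$ is Lipschitz on $S_j$.

Next suppose that $n=0$ on $T_{\alpha-1}$, where $S_{j-1}\subset T_{\alpha-1}\subset T_\alpha\subset S_j$. We claim that
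\[
|n(y)\cdot(y'-y)|\le C|y-y'|^2\qquad(y,y'\in T_\alpha).
\]
If one of the points lies in $T_{\alpha-1}$, or if they lie in different pieces, then $|n(y)|\le C|y-y'|$. If they lie in the same piece, then $|P_y^\perp(y'-y)|\le C|y-y'|^2/d_{j-1}(y)$. The claim follows in both cases.

By Whitney's extension theorem \cite[Ch.~VI]{Stein}, there is a $C^{1,1}$ function, smooth off $T_\alpha$, with value $0$ and gradient $-n$ on $T_\alpha$. We make it small in $C^0$ by composing it with a small smooth function that is the identity near $0$. Adding it to $u$ makes the gradient tangent on $T_\alpha$. The lemma follows by induction on $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adapted}]
Part (a) is Lemma \ref{lem:correct} with $\mu=0$ and $j=0$.

For (b), cut the germ off inside its stratum $Z\subset S_j\setminus S_{j-1}$. Extend it from $S_j$ by Whitney's theorem, with zero normal derivative. Then apply Lemma \ref{lem:correct} with $j+1$ in place of $j$.

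For (c), apply Lemma \ref{lem:correct} to $u=g$ and put $f=g+h$. Lemma \ref{lem:g}, with $x=\pi z$ and $x'=z$, gives the first formula in \eqref{eq:f}. Let $p\in Z\subset S_j\setminus S_{j-1}$. If $p\notin T_\alpha$, then $g_\alpha$ is smooth and $L_\alpha$ is bounded near $p$. If $p\in T_\alpha\subset S_j$, then near $p$ we have $q_\alpha=d^2/2$ and $P_\alpha^\perp=P^\perp$ on the support of $L_\alpha$. For the remaining $\alpha$, we have $Z\subset T_\alpha$.

So each $g_\alpha$ is either smooth near $p$ or zero on $Z$ near $p$, and $f|_Z$ is $C^{1,1}$ there. Finally, $\sum_{T_\alpha\subset S_j}L_\alpha=\log(1/d)+O(1)$ near $p$. Summing \eqref{eq:hessg} and discarding the other non-negative terms gives the second formula in \eqref{eq:f}.
\end{proof}

\end{document}
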